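\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{Rk}[equation]{Remark}

\newcommand{\G}{\mathrm{G}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Rea}{\operatorname{Re}}
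\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\mathrm{vol}}

\title{A Joyce manifold with only two moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed, simply connected 7-manifold with holonomy $\G$ and Betti numbers $b^2=1$, $b^3=2$ is constructed, by resolving the unique singular circle of a Joyce orbifold $\TT^7/\SL(2,7)$. The smallest value of $b^3$ known before appears to be $4$, and no construction which produces a degenerating family of metrics can go below $2$. It is also proved that, whenever $b^3=2$, the period map embeds each connected component of the moduli space as a convex sector. This gives a manifold with holonomy $\G$ for which the global Torelli theorem holds on every component and every component is contractible.
\end{abstract}

\maketitle

\section{Introduction}

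Write $\R^7=\R\oplus\C^3$, with coordinates $(s,z_0,z_1,z_2)$, and put
\[
\omega_0=\frac{i}{2}\sum_k \dd z_k\wedge \dd\overline{z}_k,\qquad
\Omega_0=\dd z_0\wedge \dd z_1\wedge \dd z_2,\qquad
\phi_0=\dd s\wedge\omega_0+\Rea\Omega_0 .
\]
The linear maps preserving $\phi_0$ form the group $\G$. A \emph{$\G$ 3-form} on an oriented 7-manifold $M$ is a 3-form $\phi$ which is equivalent to $\phi_0$ at every point, by an oriented linear isomorphism. It determines a metric $g_\phi$ and a 4-form $\psi=\star_\phi\phi$, and it is \emph{torsion-free} when $\phi$ and $\psi$ are closed.

Suppose that $M$ is closed and connected, with finite fundamental group. The metric of a torsion-free $\G$ 3-form then has holonomy exactly $\G$. Let $\cT(M)$ be the moduli space of such forms, taken modulo diffeomorphisms isotopic to the identity. Joyce \cite{JoyceI,JoyceBook} proved that the \emph{period map}
\[
P:\cT(M)\to H^3(M;\R),\qquad \phi\mapsto[\phi],
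\]
is a local diffeomorphism. So there are $b^3(M)$ moduli, one of which is the overall scale. This result leaves two basic questions open.

The first is how few moduli there can be. The only known general lower bound is $b^3\geq 1$. Among Joyce's examples \cite{JoyceII,JoyceBook} the least value of $b^3$ is attained by $(b^2,b^3)=(3,4)$; see \cite[Fig.~1]{JoyceSurvey}. To my knowledge, the later constructions \cite{Kovalev,CHNP,JK} have produced nothing smaller.

The second concerns the global shape of $\cT(M)$, and in particular whether $P$ is injective and what its image is. The results here have mostly been negative. The moduli space can be disconnected \cite{CGN}, its components can have non-trivial second homotopy group \cite{CGH}, and its natural metric can be incomplete \cite{Langlais}. I know of no manifold with holonomy $\G$ for which even one component has been determined up to homeomorphism.

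Looking for tools to study these moduli spaces, Mayther \cite{Mayther} attached spectral invariants to the critical points of Hitchin's functionals. He evaluated them on Joyce orbifolds, that is, on quotients $\TT^7/\Gamma$ of a flat torus by a finite group preserving a constant $\G$ 3-form. His formulae are averages over $\Gamma$ of traces on exterior powers of $\R^7$. The same averages count the invariant forms, and hence the moduli, of the orbifold. The present paper makes these averages as small as possible, while keeping the singular set small enough to add only one further modulus.

\begin{Thm}[See Proposition \ref{topology} and Theorem \ref{existence}]\label{mainA}
There is a closed, simply connected 7-manifold $X$ which admits metrics of holonomy $\G$ and has
\[
b^2(X)=1,\qquad b^3(X)=2.
\]
It is a resolution of a Joyce orbifold $\TT^7/\SL(2,7)$ whose singular set is a single circle.
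\end{Thm}

All known constructions of compact manifolds with holonomy $\G$ yield families of metrics which degenerate. Such a family forces $b^3\geq 2$ (Proposition \ref{rigid}), so Theorem \ref{mainA} reaches the limit of these methods. It also makes the second question tractable.

\begin{Thm}[See Theorem \ref{torelli}]\label{mainB}
Let $M$ be a closed, connected, oriented 7-manifold with finite fundamental group and $b^3(M)=2$. The period map takes each connected component of $\cT(M)$ diffeomorphically onto an open convex sector in $H^3(M;\R)$ of angle less than $\pi$. In particular, $P$ is injective on each component, and each component is contractible.
\end{Thm}

Theorem \ref{mainA} provides the first manifold to which Theorem \ref{mainB} is known to apply non-vacuously. For the component which contains the metrics constructed here, one can also divide by all diffeomorphisms.

\begin{Thm}[See Theorem \ref{component}]\label{mainC}
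There are a basis $x,y$ of $H^3(X;\R)$, with $x$ the class of the flat orbifold 3-form, a constant $\kappa\in\R$ and a component $\cC$ of $\cT(X)$ such that
\[
P(\cC)=\{\alpha x+\beta y : \beta>0,\ \alpha>\kappa\beta\}.
\]
An orientation-preserving diffeomorphism of $X$ which preserves $\cC$ fixes it pointwise. Hence this sector is also a connected component of the space of torsion-free $\G$ 3-forms modulo all orientation-preserving diffeomorphisms.
\end{Thm}

The new ingredient is the orbifold of \S\ref{sec-orb}. The irreducible embedding $\PSL(2,7)\subset\G$ is classical \cite{CohenWales}, but a linear action on a torus has a complicated singular set. Instead, the double cover $\SL(2,7)$ is made to act on the phases of a monomial representation, so that every element of order $2$ or $3$ acts freely. Some singularity has to remain, since the holonomy representation of a compact flat manifold is reducible \cite{HS}. Crystallographic groups with point group $\PSL(2,p)$ were studied from the point of view of flat manifolds by Plesken \cite{Plesken}. The resolution of the singular circle follows Joyce's method \cite{JoyceII,JoyceBook}, and the analysis is his. The concavity used in Theorem \ref{mainB} comes from Hitchin's computation of the Hessian of the volume \cite{Hitchin}; see also \cite{KL}.

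The paper does not decide whether $b^3=1$ can occur. Nor does it compare the periods of different components of $\cT(X)$, or compute $\kappa$.

\section{Preliminaries}

Cohomology has real coefficients throughout.

\subsection{The moduli space and the Hitchin functional}

Let $M$ be a closed, connected, oriented 7-manifold. Define a linear function on $H^3(M)$ by
\[
p(a)=\langle p_1(M)\cup a,[M]\rangle .
\]

\begin{Thm}[Joyce {\cite[\S10.2, \S10.4]{JoyceBook}}]\label{joyce-moduli}
Suppose that $\pi_1(M)$ is finite and that $\phi$ is a torsion-free $\G$ 3-form on $M$.
\begin{enumerate}
\item[(a)] The metric $g_\phi$ has holonomy $\G$, and $p([\phi])<0$.
\item[(b)] Every harmonic 3-form can be written as $\lambda\phi+\gamma$, where $\lambda$ is a constant and $\gamma$ is harmonic of type $27$.
\item[(c)] $\cT(M)$ is a smooth manifold and $P$ is a local diffeomorphism. A neighbourhood of the point $\phi$ is represented by a smooth family of torsion-free forms, whose tangent space at $\phi$ is the space of harmonic 3-forms.
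\end{enumerate}
\end{Thm}

The manifold $\cT(M)$ is Hausdorff, because the diffeomorphism group acts properly on Riemannian metrics \cite{Ebin}, and so on $\G$ 3-forms.

The Hitchin functional is the total volume $\cH(\phi)=\int_M\vol_\phi$. It satisfies $\|\phi\|_{L^2}^2=7\cH(\phi)$. Along any smooth path of $\G$ 3-forms,
\begin{equation}\label{variation}
\dot{\vol}_\phi=\tfrac13\,\dot\phi\wedge\psi,\qquad
\dot\psi=\star_\phi\left(\tfrac43\pi_1\dot\phi+\pi_7\dot\phi-\pi_{27}\dot\phi\right),
\end{equation}
where $\pi_1,\pi_7,\pi_{27}$ are the projections onto the irreducible $\G$-components of a 3-form. See \cite[\S6]{Bryant} and \cite{Hitchin}.

\subsection{Joyce's existence theorem}

\begin{Thm}[Joyce {\cite[Thm.~11.6.1]{JoyceBook}}]\label{joyce-exist}
Given $K_1,K_2,K_3>0$, there is $t_0>0$ with the following property. Let $0<t\leq t_0$, let $\phi$ be a closed $\G$ 3-form on a closed 7-manifold, and let $\sigma$ be a 3-form with $\dd^*\sigma=\dd^*\phi$. Assume that, with respect to $g_\phi$:
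\begin{enumerate}
\item[(i)] $\|\sigma\|_{L^2}\leq K_1t^4$, $\|\sigma\|_{C^0}\leq K_1t^{1/2}$ and $\|\dd^*\sigma\|_{L^{14}}\leq K_1$;
\item[(ii)] the injectivity radius is at least $K_2t$;
\item[(iii)] the curvature is bounded by $K_3t^{-2}$.
\end{enumerate}
Then there is a torsion-free $\G$ 3-form $\widetilde\phi$ with $[\widetilde\phi]=[\phi]$.
\end{Thm}

The form $\widetilde\phi$ is the limit of an iteration determined by $(\phi,\sigma)$. Crowley--Goette--Hertl \cite[\S6]{CGH} show that it varies continuously when $(\phi,\sigma)$ varies in a smooth family satisfying (i)--(iii) with fixed constants. This addendum is needed only for Theorem \ref{mainC}.

\subsection{The crepant resolution of $\C^3/\Z_7$}\label{sec-Y}

Let $\xi=e^{2\pi i/7}$, and let $\Z_7$ act on $\C^3$ with generator $\diag(\xi,\xi^2,\xi^4)$. The action is free away from the origin. It is normalised by the map
\[
A(z_0,z_1,z_2)=(z_1,z_2,z_0),
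\]
which preserves $\omega_0$ and $\Omega_0$. Write $r=|z|$.

Let $Y$ be the Hilbert scheme of $\Z_7$-orbits in $\C^3$. By \cite{Nakamura}, $Y\to\C^3/\Z_7$ is a projective, toric, crepant resolution, and it is an isomorphism where $r>0$. Crepancy means that $\Omega_0$ extends to a nowhere vanishing holomorphic 3-form $\Omega$ on $Y$. Since the construction is canonical, $A$ and the dilations $\delta_t(z)=tz$ lift to commuting automorphisms of $Y$.

The fan of $Y$ contains a cone of full dimension, so $Y$ is simply connected. There are three exceptional divisors, corresponding to the rays through $\frac17(1,2,4)$, $\frac17(2,4,1)$ and $\frac17(4,1,2)$, and $A$ permutes them cyclically. Their classes form a basis of $H^2(Y)$, and the odd cohomology of $Y$ vanishes \cite{ItoReid}. Therefore
\begin{equation}\label{Ycoh}
H^1(Y)=H^3(Y)=0,\qquad \dim H^2(Y)^A=1 .
\end{equation}

A K\"ahler metric on $Y$ is called ALE if it differs from the flat metric by a tensor whose $k$-th derivatives are $O(r^{-6-k})$ for all $k$. Joyce \cite[Thm.~3.3]{JoyceALE}, \cite[\S8.2]{JoyceBook} proved that the class of an ALE K\"ahler metric contains a unique Ricci-flat ALE K\"ahler metric. He also proved that its K\"ahler form is given for large $r$ by
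\begin{equation}\label{decay}
\omega_0+\ddb u,\qquad \nabla^ku=O(r^{-4-k})\quad\text{for all }k\geq0 .
\end{equation}

\begin{Lem}\label{ALE}
There is an $A$-invariant K\"ahler form $\omega_Y$ on $Y$, of the form \eqref{decay} with $u$ invariant under $A$, such that $\dd s\wedge\omega_Y+\Rea\Omega$ is a torsion-free $\G$ 3-form on $\R\times Y$. Its metric is the product metric and its 4-form is $\frac12\omega_Y^2-\dd s\wedge\Ima\Omega$. The class $[\omega_Y]$ spans $H^2(Y)^A$.
\end{Lem}

\begin{proof}
Being quasi-projective, $Y$ has a K\"ahler form $\eta$, and after averaging it is $A$-invariant. The groups $H^2(\C^3\setminus0)$ and $H^1(\C^3\setminus0,\mathcal{O})$ vanish. Hence $\eta=\ddb h$ on $\{r>0\}$, for a function $h$ which may be averaged over $\Z_7$ and $A$.

Choose constants $C>0$ and $C'$ so that $Cr^2-C'$ is less than $h$ on $\{r=1\}$ and greater than $h$ on $\{r=2\}$. On $\{1\leq r\leq 2\}$ replace $h$ by a regularised maximum \cite[Ch.~I, \S5.E]{Demailly} of these two strictly plurisubharmonic functions, and on $\{r\geq2\}$ replace it by $Cr^2-C'$. After dividing by $2C$, one obtains an $A$-invariant K\"ahler form which equals $\omega_0$ on $\{r\geq 2\}$.

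Let $\omega_Y$ be the Ricci-flat ALE K\"ahler form in its class. By uniqueness it is $A$-invariant, and then $u$ can be averaged over $A$. Its class is non-zero because $Y$ contains compact curves, so it spans $H^2(Y)^A$ by \eqref{Ycoh}. Since the metric is Ricci-flat, $\log(|\Omega|_{\omega_Y}/|\Omega_0|_{\omega_0})$ is pluriharmonic. It tends to zero at infinity, so it vanishes by the maximum principle. Thus $(\omega_Y,\Omega)$ is pointwise equivalent to $(\omega_0,\Omega_0)$. This gives the stated metric and 4-form, and both the 3-form and the 4-form are closed.
\end{proof}

\section{A Joyce orbifold with one singular circle}\label{sec-orb}

This section constructs the orbifold and describes its singular set. Let $\Gamma=\SL(2,7)$, a perfect group of order $336=2^4\cdot3\cdot7$. Fix an injective character $\chi:\F_7^\times\to\UU(1)$ and consider the set
\[
\TT^8=\left\{f:\F_7^2\setminus\{0\}\to\UU(1)\ :\ f(\lambda v)=\chi(\lambda)f(v)\text{ for all }\lambda\in\F_7^\times\right\}.
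\]
The group $\Gamma$ acts on it by $(\gamma f)(v)=f(\gamma^{-1}v)$.

Represent the eight points of $\PP=\PP^1(\F_7)$ by the vectors $v_j=(j,1)$, for $j\in\F_7$, and $v_\infty=(1,0)$. The coordinates $w_q=f(v_q)$ identify $\TT^8$ with $\UU(1)^{\PP}$. Each $\gamma\in\Gamma$ permutes these coordinates as it permutes $\PP$, and multiplies them by constant phases. So $\gamma$ multiplies $\prod_qw_q$ by a constant. These constants form a character of $\Gamma$, which is trivial because $\Gamma$ is perfect. Hence $\Gamma$ preserves the torus
\[
\TT^7=\Big\{\prod_q w_q=1\Big\}=V/\Lambda,\qquad
V=\Big\{a\in\R^{\PP}:\sum_qa_q=0\Big\},\qquad \Lambda=V\cap\Z^{\PP},
\]
where $w_q=e^{2\pi i a_q}$. The action on $\TT^7$ is affine. Its linear part is the permutation representation of $\PSL(2,7)$ on $V$. Set
\[
O=\TT^7/\Gamma,\qquad
c=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
b=\begin{pmatrix}3&0\\0&5\end{pmatrix}.
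\]
The normaliser of $\langle c\rangle$ in $\Gamma$ is the upper triangular subgroup $B=\langle c,b\rangle$, of order $42$.

\begin{Lem}\label{fixed}
Every non-trivial stabiliser of a point of $\TT^7$ has order $7$. The points with non-trivial stabiliser form eight disjoint circles, which $\Gamma$ permutes transitively. The circle fixed by $c$ has stabiliser $B$, and $b$ rotates it by one sixth of a turn.
\end{Lem}

\begin{proof}
Suppose that $\gamma$ has order $2$ or $3$. The polynomials $T^2-1$ and $T^3-1$ split over $\F_7$ with distinct roots, so $\gamma v=\lambda v$ for some $v\neq0$ and $\lambda\neq1$. For every $f$ it follows that
\[
(\gamma f)(v)=\chi(\lambda)^{-1}f(v)\neq f(v).
\]
So $\gamma$ has no fixed points, and by Cauchy's theorem every stabiliser has order $1$ or $7$.

One has $cv_j=v_{j+1}$ and $cv_\infty=v_\infty$. The fixed set of $c$ in $\TT^7$ is therefore the circle
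\[
\{w_0=\dots=w_6=w,\ \ w_\infty=w^{-7}\ :\ w\in\UU(1)\}.
\]
The eight subgroups of order $7$ are conjugate. Their fixed circles are disjoint, since a stabiliser cannot contain two of them, and so the stabiliser of the circle above is $B$. Finally $b^{-1}v_0=3v_0$, so $b$ sends $w$ to $\chi(3)w$. As $3$ generates $\F_7^\times$, the number $\chi(3)$ is a primitive sixth root of unity.
\end{proof}

Next choose coordinates adapted to this circle. Write $V=\R\oplus W$, where the line $\R$ is fixed by $c$ and $W=\{a\in V:a_\infty=0\}$. Let $s$ be a linear coordinate on the line, and define
\[
z_k(a)=\sum_{j\in\F_7}\xi^{2^kj}a_j,\qquad k\in\Z/3 .
\]
The residues $\pm1,\pm2,\pm4$ exhaust $\F_7^\times$, so $(z_0,z_1,z_2)$ identifies $W$ with $\C^3$. On $\PP$, the elements $c$ and $b$ fix $\infty$ and act by $j\mapsto j+1$ and $j\mapsto 2j$. Consequently their linear parts both fix $s$, and act on $\C^3$ by
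\begin{equation}\label{linear}
c=\diag(\xi,\xi^2,\xi^4),\qquad b=A .
\end{equation}

\begin{Prop}\label{orbifold}
The orbifold $O$ has $b^1(O)=b^2(O)=0$ and $b^3(O)=1$. After multiplying $s$ and $z$ by suitable non-zero constants, the form $\phi_0=\dd s\wedge\omega_0+\Rea\Omega_0$ on $V$ is $\Gamma$-invariant. Thus $O$ is a Joyce orbifold.
\end{Prop}

\begin{proof}
The group $H^k(O)$ is the space of $\Gamma$-invariant elements of $\bigwedge^kV^*$. The character calculation in Appendix \ref{app} gives its dimension for $k\leq3$, and shows that $V$ is irreducible. Let $\phi$ be a non-zero invariant 3-form.

The eigenvalues of $c$ on $V\otimes\C$ are the seventh roots of unity, each with multiplicity one. The three-element subsets of $\F_7$ with sum zero are the three sets $\{0,j,-j\}$, together with $\{1,2,4\}$ and $\{3,5,6\}$. So the $c$-invariant complex 3-forms are spanned by the forms $\dd s\wedge\dd z_k\wedge\dd\overline z_k$, together with $\Omega_0$ and $\overline\Omega_0$. Invariance under $b$ now gives
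\[
\phi=\lambda\,\dd s\wedge\omega_0+\Rea(\mu\,\Omega_0),\qquad \lambda\in\R,\ \mu\in\C .
\]

If $\lambda=0$, the vectors whose contraction with $\phi$ vanishes form a proper, non-zero, invariant subspace of $V$. If $\mu=0$, the 1-forms whose wedge product with $\phi$ vanishes form such a subspace of $V^*$. Both possibilities contradict irreducibility. Hence one can rescale $z$ by a cube root of $\mu$, and then rescale $s$, to obtain $\phi=\phi_0$. These rescalings do not affect \eqref{linear}.
\end{proof}

From now on $O$ carries the form $\phi_0$, with its metric and orientation. By Lemma \ref{fixed}, the singular set of $O$ is one circle $S$. A tube around $S$ is the quotient by $B$ of a tube around the fixed circle of $c$. So by \eqref{linear} there are $\epsilon>0$ and $\ell\neq0$ such that $S$ has a neighbourhood
\begin{equation}\label{tube}
N_0=\big(\R\times\{z\in\C^3/\Z_7:r<3\epsilon\}\big)/\Z,
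\qquad 1\cdot(s,z)=(s+\ell,Az).
\end{equation}

\begin{Prop}\label{pi1O}
The topological space $O$ is simply connected.
\end{Prop}

\begin{proof}
Let $\widetilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to $V$. It is an extension of $\Gamma$ by $\Lambda$. By Armstrong's theorem \cite{Armstrong}, $\pi_1(O)=\widetilde\Gamma/H$, where $H$ is the normal subgroup generated by the elements which have a fixed point.

The element $c$ lifts to a linear map $\tilde c$, which lies in $H$. Since the conjugates of $c$ generate $\Gamma$, the group $H$ surjects onto $\Gamma$. Let $(e_q)$ be the standard basis of $\Z^{\PP}$. The commutator of the translation by $e_0-e_\infty$ with $\tilde c$ belongs to $H$, and it is the translation by
\[
(e_0-e_\infty)-(e_1-e_\infty)=e_0-e_1 .
\]
As $\Gamma$ acts 2-transitively on $\PP$, it follows that $H$ contains every translation $e_q-e_{q'}$. These generate $\Lambda$, so $H=\widetilde\Gamma$.
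\end{proof}

\section{The topology of the resolution}

Let
\[
N=\big(\R\times\{r<3\epsilon\}\big)/\Z,\qquad \{r<3\epsilon\}\subset Y,
\]
where $\Z$ acts by the formula in \eqref{tube}. Let $U=O\setminus S$. The part of $N$ where $r>0$ is identified with $N_0\setminus S$, and gluing along it produces a closed, connected 7-manifold
\[
X=U\cup N .
\]
The 1-form $\dd s$ is defined on $N$, and so is every $A$-invariant form on $Y$.

\begin{Prop}\label{topology}
The manifold $X$ is simply connected, with $b^2(X)=1$ and $b^3(X)=2$. More precisely, restriction gives an isomorphism $H^3(X)\cong H^3(U)\oplus H^3(N)$, and a basis of $H^3(X)$ is
\[
x=([\phi_0],0),\qquad y=(0,[\dd s\wedge\omega_Y]).
\]
\end{Prop}

\begin{proof}
Both $N$ and $N_0$ fibre over a circle with simply connected fibres. So the resolution map $N\to N_0$ induces an isomorphism of fundamental groups. Applying van Kampen's theorem to $X=U\cup N$ and to $O=U\cup N_0$ gives $\pi_1(X)\cong\pi_1(O)$, which is trivial by Proposition \ref{pi1O}.

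The intersection $U\cap N$ retracts onto the mapping torus of $A$ acting on $S^5/\Z_7$. Its cohomology is spanned by $[\dd s]$ in degree $1$, and vanishes in degrees $2$ and $3$. The class $[\dd s]$ extends over both $N$ and $N_0$. For $k=2,3$ the Mayer--Vietoris sequences therefore give
\[
H^k(X)\cong H^k(U)\oplus H^k(N),\qquad H^k(O)\cong H^k(U)\oplus H^k(N_0)=H^k(U).
\]
By Proposition \ref{orbifold}, $H^2(U)=0$ and $H^3(U)$ is spanned by $[\phi_0]$.

Finally, $N$ is homotopy equivalent to the mapping torus of $A$ acting on $Y$. Since $A$ has finite order,
\[
H^k(N)=H^k(Y)^A\oplus[\dd s]\cup H^{k-1}(Y)^A .
\]
By \eqref{Ycoh} and Lemma \ref{ALE}, $H^2(N)$ is spanned by $[\omega_Y]$ and $H^3(N)$ is spanned by $[\dd s\wedge\omega_Y]$.
\end{proof}

\section{Torsion-free $\G$ 3-forms on the resolution}

The proof of Theorem \ref{mainA} is completed by the following result and Theorem \ref{joyce-moduli}(a).

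\begin{Thm}\label{existence}
For all sufficiently small $t>0$ there is a torsion-free $\G$ 3-form $\widetilde\phi_t$ on $X$ with
\[
[\widetilde\phi_t]=x+t^2y .
\]
These forms depend continuously on $t$. Moreover $p(x)=0$.
\end{Thm}

\begin{proof}
Put $\omega_t=t^2\delta_{1/t}^*\omega_Y$. Since $t^3\delta_{1/t}^*\Omega=\Omega$, the form $\dd s\wedge\omega_t+\Rea\Omega$ is a torsion-free $\G$ 3-form on $\R\times Y$. For small $t$, equation \eqref{decay} shows that on $\{r\geq\epsilon/2\}$
\[
\omega_t=\omega_0+\ddb u_t,\qquad u_t(z)=t^2u(z/t),
\]
and that $u_t=O(t^6)$ there, together with all its derivatives.

Choose a smooth function $\rho(r)$ which is $1$ for $r\leq\epsilon$ and $0$ for $r\geq2\epsilon$. Let $\widehat\omega_t$ be the closed, $A$-invariant 2-form which equals $\omega_t$ where $r\leq\epsilon$ and equals $\omega_0+\ddb(\rho u_t)$ where $r\geq\epsilon$. On $N$ define closed forms
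\[
\phi_t=\dd s\wedge\widehat\omega_t+\Rea\Omega,\qquad
\widehat\psi_t=\tfrac12\widehat\omega_t^2-\dd s\wedge\Ima\Omega .
\]
They agree with $\phi_0$ and $\star_{\phi_0}\phi_0$ where $r\geq2\epsilon$, and so they extend over $X$.

Let $R\subset N$ be the compact region $\{\epsilon\leq r\leq2\epsilon\}$. Outside $R$, the form $\phi_t$ is a $\G$ 3-form with 4-form $\widehat\psi_t$. On $R$, the two forms differ from the flat ones by $O(t^6)$ in every $C^k$ norm. So $\phi_t$ is a closed $\G$ 3-form on $X$ when $t$ is small. Define
\[
\sigma_t=\phi_t-\star_{\phi_t}\widehat\psi_t .
\]
Then $\dd^*\sigma_t=\dd^*\phi_t$, because $\widehat\psi_t$ is closed. Also $\sigma_t$ is supported in $R$ and is $O(t^6)$ in $C^1$. Hence condition (i) of Theorem \ref{joyce-exist} holds.

Now consider the metric $t^{-2}g_{\phi_t}$. When $t$ is small, every unit ball for this metric is either isometric to a unit ball in the fixed manifold $(\R\times Y,\ \dd s^2+g_{\omega_Y})$, or close in $C^2$ to a Euclidean unit ball. Since $Y$ is ALE, $\R\times Y$ has bounded curvature and positive injectivity radius. This gives conditions (ii) and (iii), with constants independent of $t$.

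Theorem \ref{joyce-exist} now provides torsion-free forms $\widetilde\phi_t$ with $[\widetilde\phi_t]=[\phi_t]$. On each interval $[t_1,2t_1]$ its hypotheses hold with the single parameter $t_1$, and with constants independent of $t_1$. So the addendum to that theorem shows that $\widetilde\phi_t$ is continuous in $t$.

It remains to compute the cohomology classes. The open set $U$ retracts onto a subset where $\phi_t=\phi_0$, so $[\phi_t]$ restricts to $[\phi_0]$ on $U$. On $Y$, the form $\Rea\Omega$ is exact by \eqref{Ycoh}. The form $\widehat\omega_t-t^2\omega_Y$ is also exact, because $\widehat\omega_t-\omega_t=\ddb((\rho-1)u_t)$ and dilations act trivially on cohomology. Primitives for both can be averaged over $A$. Thus $[\phi_t]$ restricts to $t^2[\dd s\wedge\omega_Y]$ on $N$, and $[\phi_t]=x+t^2y$.

Lastly, $g_{\phi_t}$ is flat outside a compact subset of $N$, so its first Pontryagin form has compact support in $N$. The class $x$ vanishes on $N$, and therefore $p(x)=0$.
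\end{proof}

\section{Moduli spaces with $b^3\leq2$}

Throughout this section, $M$ is a closed, connected, oriented 7-manifold with finite fundamental group. The group $(0,\infty)$ acts on $\cT(M)$ by $\phi\mapsto\lambda\phi$, preserving each component, and $P$ is equivariant. Define
\[
L=\{a\in H^3(M):p(a)=-1\}.
\]
Given a component $\cC$ of $\cT(M)$, put $\cC_1=\cC\cap P^{-1}(L)$. By Theorem \ref{joyce-moduli}(a), scaling gives a diffeomorphism
\begin{equation}\label{product}
\cC\cong\cC_1\times(0,\infty).
\end{equation}
So $\cC_1$ is a connected Hausdorff manifold, and $P:\cC_1\to L$ is a local diffeomorphism.

The first consequence is that $b^3(X)$ cannot be lowered by a construction of the same kind.

\begin{Prop}\label{rigid}
If $b^3(M)=1$, then all the metrics in a continuous path of torsion-free $\G$ 3-forms on $M$ are homothetic. In particular, after normalising their volume, they have the same diameter and the same maximal curvature.
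\end{Prop}

\begin{proof}
In this case $L$ is a point, so each $\cC_1$ is a point. By \eqref{product}, each component of $\cT(M)$ consists of the rescalings of one form.
\end{proof}

When $b^3(M)=2$, the shape of a component is controlled by the Hitchin functional.

\begin{Lem}\label{concave}
Let $\phi_\tau$ be a smooth path in $\cT(M)$ with $[\phi_\tau]=a+\tau a'$, where $a$ and $a'$ are linearly independent. Then the function $\cH(\phi_\tau)^{3/7}$ has negative second derivative.
\end{Lem}

\begin{proof}
It is enough to work at $\tau=0$. By Theorem \ref{joyce-moduli}(b) and (c), the path can be represented by torsion-free forms with
\[
\dot\phi=\lambda\phi+\gamma\quad\text{at }\tau=0,
\]
where $\lambda$ is constant and $\gamma$ is harmonic of type $27$. Since $a'$ is not a multiple of $a$, the form $\gamma$ is non-zero.

The forms $\psi_\tau$ are closed, so the first formula in \eqref{variation} gives
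\[
\dot\cH=\tfrac13\langle a'\cup[\psi_\tau],[M]\rangle
\]
for all $\tau$ near $0$. Differentiate this and use the second formula in \eqref{variation}. At $\tau=0$ the result is
\[
\dot\cH=\frac73\lambda\cH,\qquad
\ddot\cH=\frac13\int_M\dot\phi\wedge\dot\psi=\frac{28}{9}\lambda^2\cH-\frac13\|\gamma\|_{L^2}^2 .
\]
Hence
\[
\frac{\dd^2}{\dd\tau^2}\cH^{3/7}
=\frac37\cH^{-4/7}\left(\ddot\cH-\frac47\frac{\dot\cH^2}{\cH}\right)
=-\frac17\cH^{-4/7}\|\gamma\|_{L^2}^2<0 .\qedhere
\]
\end{proof}

\begin{Thm}\label{torelli}
Suppose that $b^3(M)=2$, and let $\cC$ be a component of $\cT(M)$. Then $P$ maps $\cC$ diffeomorphically onto the cone over an open interval $I\subset L$, and $I\neq L$.
\end{Thm}

\begin{proof}
Here $L$ is an affine line. Any two distinct points of the connected Hausdorff manifold $\cC_1$ are joined by an embedded arc. On this arc $P$ is continuous and locally injective with values in a line, so it is strictly monotone. Therefore $P$ is injective on $\cC_1$, and maps it diffeomorphically onto an open interval $I\subset L$. By \eqref{product}, $P$ maps $\cC$ diffeomorphically onto the cone over $I$.

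The function $\cH^{3/7}$ can now be regarded as a function on $I$. It is positive, and it is strictly concave by Lemma \ref{concave}. A concave function on a whole line which is bounded below is constant, so $I\neq L$.
\end{proof}

The cone over $L$ is a half-plane. The cone over a proper open subinterval is thus a convex sector of angle less than $\pi$, and Theorem \ref{mainB} follows.

\section{The component containing the resolved metrics}

\begin{Thm}\label{component}
Let $\cC$ be the component of $\cT(X)$ which contains the forms $\widetilde\phi_t$ of Theorem \ref{existence}. There is $\kappa\in\R$ such that
\[
P(\cC)=\{\alpha x+\beta y:\beta>0,\ \alpha>\kappa\beta\}.
\]
If an orientation-preserving diffeomorphism $F$ of $X$ satisfies $F^*\cC=\cC$, then $F^*$ is the identity on $H^3(X)$ and on $\cC$.
\end{Thm}

\begin{proof}
One has $p(x)=0$ and $p(x+t^2y)<0$, so $p(y)<0$. The line $\{\alpha x+y:\alpha\in\R\}$ is thus a positive multiple of $L$. By Theorem \ref{torelli}, the set
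\[
\{\alpha\in\R:\alpha x+y\in P(\cC)\}
\]
is an open interval different from $\R$. It contains $t^{-2}$ for all small $t>0$, so it has the form $(\kappa,\infty)$. This proves the first statement.

The linear map $F^*$ preserves the function $p$ and the sector $P(\cC)$. The edges of the sector are spanned by $x$ and by $\kappa x+y$, and $p$ vanishes only on the first. So $F^*$ preserves each edge. It fixes $\kappa x+y$, because $p(\kappa x+y)\neq0$. It multiplies $x$ by a positive number, which must equal $\det F^*$. Since $F^*$ preserves the integral lattice, this number is $1$. Hence $F^*$ is the identity on $H^3(X)$. As $P$ is injective on $\cC$, it is also the identity on $\cC$.
\end{proof}

The orientation-preserving diffeomorphisms of $X$ permute the components of $\cT(X)$. By Theorem \ref{component}, $\cC$ therefore maps homeomorphically onto a component of the quotient. This completes the proof of Theorem \ref{mainC}.

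\begin{Rk}
The edge spanned by $x$ corresponds to the flat orbifold $O$. The second edge lies strictly inside the half-plane $\{p<0\}$, so the inequality of Theorem \ref{joyce-moduli}(a) does not account for it. It is forced by the concavity of the volume, and the proof says nothing about how the metrics behave as their periods approach it. Describing this second limit is a natural next problem.
\end{Rk}

\begin{Rk}
Let $m_k$ be the average over $\Gamma$ of the trace on $\bigwedge^kV$. Mayther's formulae \cite{Mayther} for the spectral Morse indices of a Joyce orbifold read $\mu_3=-(m_2-2m_1+1)$ and $\mu_4=-(m_3-m_2-2)$. For $O$ one has $(m_1,m_2,m_3)=(0,0,1)$, and so
\[
\mu_3(O)=-1,\qquad \mu_4(O)=1 .
\]
By contrast, $\mu_4$ is negative in all the examples evaluated in \cite{Mayther}.
\end{Rk}

\appendix

\section{Characters of the exterior powers of $V$}\label{app}

The character $\theta$ of $V$ is one less than the number of fixed points on $\PP$. The stabiliser of a point of $\PP$ in $\PSL(2,7)$ has order $21$, so elements of even order have no fixed points. Elements of order $3$ have two, and elements of order $7$ have one. The characters of $\bigwedge^2V$ and $\bigwedge^3V$ are
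\[
\theta_2(g)=\frac{\theta(g)^2-\theta(g^2)}{2},\qquad
\theta_3(g)=\frac{\theta(g)^3-3\theta(g)\theta(g^2)+2\theta(g^3)}{6}.
\]
Their values on $\PSL(2,7)$ are as follows. The last column is the sum over all $168$ elements.
\[
\begin{array}{c|rrrrr|r}
\text{order of }g&1&2&3&4&7&\\
\text{number of elements}&1&21&56&42&48&\text{sum}\\\hline
\theta(g)&7&-1&1&-1&0&0\\
\theta(g)^2&49&1&1&1&0&168\\
\theta_2(g)&21&-3&0&1&0&0\\
\theta_3(g)&35&3&2&-1&0&168
\end{array}
\]
The row for $\theta(g)^2$ shows that $V$ is irreducible. The other three rows show that the invariant subspaces of $V^*$, $\bigwedge^2V^*$ and $\bigwedge^3V^*$ have dimensions $0$, $0$ and $1$.

\end{document}
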